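\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\renewcommand{\thepart}{\Alph{part}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\T}{\mathbb T}
\newcommand{\m}{\mathfrak m}\newcommand{\n}{\mathfrak n}\newcommand{\M}{\mathfrak M}
\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}\newcommand{\cC}{\mathcal C}\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}\newcommand{\cH}{\mathcal H}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\SL}{\operatorname{SL}}
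\newcommand{\PSL}{\operatorname{PSL}}\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SO}{\operatorname{SO}}\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Gal}{\operatorname{Gal}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ad}{\operatorname{ad}}\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\tors}{\mathrm{tors}}\newcommand{\red}{\mathrm{red}}

\title[Torsion growth for congruence subgroups of $\SO(n,1)$]{Subexponential growth of torsion in the homology of congruence subgroups of $\SO(n,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
Let $\Gamma$ be the integral orthogonal group of a form of signature $(n,1)$, with $n\ge4$. Along levels such as $\operatorname{lcm}(1,\dots,x)$, we prove that the torsion in the first homology of its principal congruence subgroups grows subexponentially, and that the first mod $p$ Betti number grows sublinearly for every $p$. The coefficients are arbitrary and may be trivial. For these towers we obtain the Bergeron--Venkatesh conjecture in all degrees for $\SO(4,1)$, and in all degrees but the middle one for $\SO(5,1)$.

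\tableofcontents

\section{Introduction}

\noindent Analytic torsion measures an alternating product of orders of torsion groups. To learn the size of a single group, one needs an independent reason why the others are small. This paper supplies such a reason for arithmetic hyperbolic manifolds. It comes from the Galois representations attached to their totally geodesic $3$-manifolds.

\subsection{The conjecture and earlier work}

Let $\Gamma$ be an arithmetic subgroup of a semisimple $\Q$-group with symmetric space $X$ and deficiency $\delta$. An \emph{arithmetic module} is a $\Gamma$-stable lattice $L$ in a rational representation. The following was stated for cocompact groups in \cite{BV} and extended to the non-cocompact case in \cite{AGMY} and \cite[Conjecture 1.10]{MR}.

\begin{conj}[Bergeron--Venkatesh]\label{conj}
For a decreasing sequence of congruence subgroups $\Gamma_i$ with trivial intersection, $\log|H_j(\Gamma_i,L)_\tors|/[\Gamma:\Gamma_i]$ converges. The limit is nonzero exactly when $\delta=1$ and $j=(\dim X-1)/2$.
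\end{conj}

For strongly acyclic $L$ and cocompact $\Gamma$, the alternating sum over $j$ was computed in \cite{BV}. M\"uller and Rochon \cite{MR} proved exponential growth for odd-dimensional cusped hyperbolic manifolds, in some degree of the predicted parity. Matz and M\"uller \cite{MzM} extended the approximation theorem for analytic torsion to many non-cocompact groups, and Berland \cite{Be} gave it a power-saving error term. As \cite{Be} points out, such estimates leave open the possibility of cancellation between degrees. They also exclude trivial coefficients.

Subexponential bounds in a single degree are known below the $\Q$-rank, by Ab\'ert--Bergeron--Fr\k{a}czyk--Gaboriau \cite{ABFG}, and in degree one in higher real rank, by Slutsky \cite{Sl}. Neither applies in positive degree to hyperbolic manifolds. The conjecture also predicts that mod $p$ Betti numbers of hyperbolic manifolds grow sublinearly away from the middle degrees. Chen \cite{Ch}, building on \cite{AOS}, recently proved this for the limit over \emph{all} finite covers. His proof uses cyclic covers of large degree, which congruence towers do not provide.

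\subsection{Results on torsion homology}

Let $f$ be an integral quadratic form of signature $(n,1)$ with $n\geq4$, for instance $a_1x_1^2+\dots+a_nx_n^2-x_{n+1}^2$. It is isotropic over $\Q$ by Meyer's theorem. Put $\Gamma=\SO(f,\Z)\cap\SO_0(n,1)$, and let $\Gamma(N)$ be the kernel of reduction modulo $N$. Write $\omega(N)$ for the number of primes dividing $N$.

\begin{defn}
A sequence of integers $N\to\infty$ is \emph{balanced} if $\omega(N)/\log\log N\to\infty$ and if, for all coprime $a$ and $b$, the number of primes $\ell\equiv a\pmod b$ with $\ell\,\|\,N$ is $(1/\varphi(b)+o(1))\,\omega(N)$.
\end{defn}

The products of all primes up to $x$ form a balanced sequence. So do the numbers $\operatorname{lcm}(1,\dots,x)$, which give a tower cofinal among all congruence subgroups.

\begin{thm}\label{main}
Let $n\ge4$, let $L$ be any arithmetic module, and let $N$ run through a balanced sequence. If $j\le1$ or $j\ge n-2$, then
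\[
\lim_{N\to\infty}\frac{\log|H_j(\Gamma(N),L)_\tors|}{[\Gamma:\Gamma(N)]}=0 .
\]
Moreover $\dim H_1(\Gamma(N),L/pL)=o([\Gamma:\Gamma(N)])$ for every prime $p$.
\end{thm}

\begin{cor}\label{cor4}
Let $n=4$. Along balanced levels, Conjecture \ref{conj} holds in every degree and for every $L$, including $L=\Z$. For every prime $p$, the ratio $\dim H_j(\Gamma(N),\F_p)/[\Gamma:\Gamma(N)]$ tends to $\chi(\Gamma)$ if $j=2$ and to $0$ otherwise.
\end{cor}

\begin{cor}\label{cor5}
Let $n=5$. Along balanced levels, $\log|H^j(\Gamma(N),L)_\tors|=o([\Gamma:\Gamma(N)])$ for every $j\ne3$ and every $L$. Thus the exponential growth found in \cite[Corollary 1.4]{MR} takes place in $H^3$ and in no other degree.
\end{cor}

We do not treat all sequences of levels; powers of one prime are not covered. We obtain no rate of convergence, we do not determine the limit in the middle degree for $n=5$, and for $n\ge6$ the degrees $2\le j\le n-3$ remain open.

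\subsection{Results on restriction maps}

The group $\Gamma$ contains Bianchi subgroups over infinitely many imaginary quadratic fields. Our main technical result, Theorem \ref{restr}, concerns any $10(n+1)$ of them with distinct fields. It says that each generalized Hecke eigenspace in $H^1(\Gamma(N),\Z/p^r)$ has the following property for at least one of these subgroups: its restriction involves only Galois representations that have small image or whose projective splitting field is Galois over $\Q$. This holds for every $p$, including $2$, and no Galois representation for $\Gamma$ itself is needed.

The proof sets two facts against each other. First, a class that comes from the larger group becomes, after multiplication by an Euler factor, a norm from a Taylor--Wiles cover of the Bianchi manifold. This is a tame norm relation of the kind used to build Euler systems (see \cite{Zh,CFL}). We derive it from the Brauer homomorphism of Treumann--Venkatesh \cite{TV}. Second, such norms vanish in degree one. This is a form of the codimension estimate of Calegari--Geraghty \cite{CG}. To prove it unconditionally we adapt the degree-shifting method of \cite{ACC,CN}, use the Emerton--Gee stack \cite{EG}, and at $p=2$ borrow a device of Khare--Wintenberger \cite{KW}. Having several fields lets us make the Euler factor invertible for one of them.

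\subsection{Outline of the paper}

Part A proves Theorem \ref{restr}. Section \ref{s:prelim} fixes notation. Sections \ref{s:ell} and \ref{s:p} describe the ramification of the Galois representations attached to torsion Bianchi classes. Section \ref{s:TW} proves that norms vanish, Section \ref{s:norm} proves the norm relation, and Section \ref{s:restr} combines the two. In Part B, Section \ref{s:count} shows that the eigensystems left over occupy a very small part of the regular representation. This is where balanced levels are used. Section \ref{s:final} deduces Theorem \ref{main}.

\part{Restricting torsion classes to Bianchi subgroups}

\section{Preliminaries}\label{s:prelim}

\noindent Throughout Part A, $p$ is any prime, $k=\overline\F_p$ and $A=W(k)/p^r$. When convenient we descend from $k$ to the residue field $\F=\cO/\varpi$ of a large finite extension of $\Q_p$. We let $F$ be an imaginary quadratic field of discriminant less than $-8$, and $c$ a complex conjugation.

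\subsection{Bianchi manifolds}

Let $U=\prod U_v\subset\GL_2(\widehat\cO_F)$ be open and contained in the principal congruence subgroup $U(30\operatorname{disc}F)$. Put
\[
Y_U=\GL_2(F)\backslash(\mathbb H^3\times\GL_2(\mathbb A_F^\infty))/U .
\]
Its identity component has fundamental group $\Lambda_U=\SL_2(F)\cap U$. We write $\Lambda(N')=\Lambda_{U(N')}$, and $x_!$ for the extension by zero to $Y_U$ of a cohomology class $x$ of $\Lambda_U$.

Let $S$ be a finite set of primes containing $p$ and the primes where $U$ is not maximal. We also write $S$ for the set of places of $F$ above these, and $|S|$ for the number of places. Let $\mathbf T^S$ be the Hecke algebra away from $S$. To a maximal ideal $\m$ occurring in the mod $p$ cohomology of $Y_U$, Scholze attaches a semisimple $\rho_\m:\Gal_F\to\GL_2(k)$, unramified outside $S$. If $\rho_\m$ is irreducible, it deforms to the localized Hecke algebra modulo a nilpotent ideal of absolutely bounded exponent. See \cite[\S5.4]{Sch} and \cite[Theorems 2.3.5, 2.3.7]{ACC}. We write $\alpha_v^{\pm1}$ for the ratios of the eigenvalues of $\rho_\m(\mathrm{Frob}_v)$.

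The double cosets of $\operatorname{diag}(\varpi_v,\varpi_v^{-1})$ generate the Hecke algebra of $\SL_2$ inside $\mathbf T^S$, and they preserve the components of $Y_U$. Their eigenvalues are $q_v(\alpha_v+\alpha_v^{-1}+1)-1$. Hence the maximal ideal $\n$ of this subalgebra lying under $\m$ determines $(\ad\rho_\m)^{\rm ss}$. It therefore determines the kernel $\cK_\n$ of the projective representation $\mathbb P\rho_\m$.

If $\rho_\m$ is irreducible, then $H^0$ vanishes at $\m$ and at $\n$. So for congruence subgroups $\Lambda'\lhd\Lambda$ of $\SL_2(F)$ with level supported in $S$, the Hochschild--Serre sequence gives
\begin{equation}\label{inv}
H^1(\Lambda,\cdot)_\n=H^1(\Lambda',\cdot)_\n^{\Lambda/\Lambda'} .
\end{equation}
The same holds for the spaces $Y_U$ at $\m$.

\subsection{Large eigensystems}

Fix $B\ge10^3$.

\begin{defn}
The ideal $\n$, or any $\m$ above it, is \emph{$B$-large} if $\Gal_F/\cK_\n$ is non-solvable of order greater than $B$, and $\cK_\n$ is not normal in $\Gal_\Q$.
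\end{defn}

For a representation $\rho$ of $\Gal_F$, put $\rho^\perp=\rho^{c,\vee}(-3)$ and $\tilde\rho=\rho\oplus\rho^\perp$. We also use the condition
\begin{equation}\tag{$*$}
\rho_\m\text{ is irreducible, and some }\sigma\in\Gal_{F(\zeta_p)}\text{ has four distinct eigenvalues on }\tilde\rho_\m .
\end{equation}
Let $\Omega\subset\Gal_\Q$ be the subgroup fixing the maximal solvable extension of $\Q$.

\begin{lem}\label{group}
Let $\m$ be $B$-large and $\rho=\rho_\m$.
\begin{enumerate}
\item[(a)] We have $\mathbb P\rho(\Omega)=\PSL_2(\F')$ and $\mathbb P\rho(\Gal_F)\subset\PGL_2(\F')$ for a finite field $\F'$ with $|\F'|^3>B$. The joint image of $\Omega$ under $\mathbb P\rho$ and $\mathbb P\rho^c$ is the product of the two images. If $\rho'$ is $B$-large over a field $F'\neq F$, the same holds for $\mathbb P\rho,\mathbb P\rho^c,\mathbb P\rho',\mathbb P\rho'^c$. In particular $(*)$ holds.
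\item[(b)] We have $H^1(\PSL_2(\F'),\ad\rho)=0$. If $\rho(\sigma)$ has distinct eigenvalues, then $(\sigma-1)\ad\rho$ contains no nonzero $\Omega$-stable subspace.
\end{enumerate}
\end{lem}

\begin{proof}
The images are given by Dickson's theorem. The group $\cK_\n$ consists of the elements of $\Gal_F$ that act trivially on $\Omega/(\Omega\cap\cK_\n)$. So the normalizer of $\Omega\cap\cK_\n$ in $\Gal_\Q$ is exactly $\Gal_F$. The kernels on $\Omega$ of the representations in (a) are therefore distinct, and Goursat's lemma applies.

For the vanishing of $H^1$, see \cite[Lemma 2.48]{DDT} and, for $p=2$, \cite[Lemma 42]{Di}. A nonzero stable subspace contains a nonzero matrix fixed by the upper unipotent group. It follows that it contains either the scalars, or a nilpotent matrix and hence all of $\ad^0\rho$. But in an eigenbasis of $\rho(\sigma)$, all matrices in $(\sigma-1)\ad\rho$ have zero diagonal.
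\end{proof}

\subsection{The unitary group}

Let $\tilde G=\operatorname U(2,2)$ be the quasi-split unitary group for $F/\Q$. Its Siegel parabolic $P$ has Levi factor $M=\operatorname{Res}_{F/\Q}\GL_2$ and an abelian unipotent radical of dimension $4$, with Lie algebra $\mathfrak u$. We write $\tilde X$ for a locally symmetric space of $\tilde G$, and $\partial\tilde X$ for its Borel--Serre boundary. Under the Satake map, $\m$ pulls back to an ideal $\tilde\m$ of the Hecke algebra $\tilde{\mathbf T}^S$ of $\tilde G$, with Galois representation $\tilde\rho_\m$. We do not assume that $p$ splits in $F$.

\begin{lem}\label{cusp}
A cohomological cuspidal representation $\pi$ of $\tilde G$ has an associated semisimple $r_\pi:\Gal_F\to\GL_4(\overline\Q_p)$ with the following properties.
\begin{enumerate}
\item[(a)] If $v$ lies over a prime $\ell$ split in $F$, the inertial type of $r_\pi$ at $v$ is that of $\pi_\ell$, viewed as a representation of $\GL_4(F_v)$.
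\item[(b)] At $v\mid p$, the representation $r_\pi$ is de Rham, with Hodge--Tate weights determined by the weight of $\pi$. Its inertial type lies in a finite set depending only on the Bernstein component of $\pi_p$.
\item[(c)] If $p$ is unramified and $\pi_p$ is a subquotient of the principal series attached to characters $\chi_1,\chi_2$ of $(F\otimes\Q_p)^\times$, this type is $\chi_1\oplus\chi_2\oplus\chi_1^{-c}\oplus\chi_2^{-c}$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{Sh}, $\pi$ has a base change $\Pi$ to $\GL_4/F$. It is compatible with $\pi$ at all split primes, at almost all other primes, and on infinitesimal characters. The representation $r_\pi$ is the one attached to $\Pi$, and it has the inertial types of $\Pi$ at every finite place; see \cite[Theorem 2.3.3]{ACC} and \cite{Ca}. It remains to treat a non-split $p$, with place $v$ above it.

Let $\xi$ be a Hecke character of $F$ of finite order. We use the doubling $\gamma$-factors of \cite[Theorem 4]{LR}. The partial $L$-functions of $\pi\times\xi$ and $\Pi\otimes\xi$ agree. Their archimedean $\gamma$-factors agree up to a constant, since to that precision they depend only on the infinitesimal character. By the two functional equations, the finite product over $\ell$ of $\gamma(s,\pi_\ell\times\xi_\ell)/\gamma(s,\Pi_\ell\otimes\xi_\ell)$ is constant. The factors are rational functions of the algebraically independent functions $\ell^{-s}$, so each is constant.

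As a function of $q_v^{-s}$, the factor $\gamma(s,\Pi_v)$ has order at $0$ at least the conductor exponent of $\Pi_v$, up to a fixed shift. By multiplicativity, the order of $\gamma(s,\pi_p)$ is bounded on a Bernstein component. So the conductor is bounded, which gives (b). The product of the nonzero poles of $\gamma(s,\Pi_v\otimes\xi_v)$, divided by the product of its nonzero zeros, is $q_v^{-m}$, where $m$ is the multiplicity of $\xi_v^{-1}$ in the inertial type. Varying $\xi$ and using multiplicativity again gives (c).
\end{proof}

\section{Ramification at primes dividing the level}\label{s:ell}

\noindent Let $\ell\neq p$ be a prime. Lusztig series of $\GL_j(\F_\ell)$ are indexed by tame semisimple inertial types of dimension $j$, additively under Harish-Chandra induction. The vectors of principal level $\ell$ in an irreducible representation of $\GL_j(\Q_\ell)$ lie in the series of its inertial type \cite{SZ}. The reduction modulo $p$ of the type is constant on $p$-blocks \cite{BM}, so every irreducible $k$-representation has a \emph{reduced type}.

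Similarly, an irreducible complex character of $\SL_2(\F_\ell)$ is attached to a character of a torus of order $\ell\pm1$. We call the order of that character its \emph{toral order}. Its prime-to-$p$ part is constant on $p$-blocks, and we denote it by $o(\sigma)$ for any irreducible $k$-representation $\sigma$ in the block.

\begin{prop}\label{types}
Let $U=U(N')$, and let $\ell\,\|\,N'$ be split in $F$ and prime to $30p$. Assume that the prime-to-$p$ part of $\ell-1$ exceeds $4$. Let $v\mid\ell$, and let $\sigma$ be a constituent of the interior cohomology $H^1_!(Y_U,k)_\m$ as an $\SL_2(\cO_F/v)$-module. Then $(\rho_\m|_{I_v})^{\rm ss}$ is a sum of two tame characters whose ratio has order $o(\sigma)$.
\end{prop}

We stress that $\rho_\m$ may be reducible here.

\begin{proof}
Choose an $M(\F_\ell)$-constituent lying over $\sigma$. View $M(\F_\ell)$ as the block diagonal subgroup of $\GL_4(\cO_F/v)$. Let $t$ and $t^\perp$ be the reduced types on the blocks coming from $v$ and $\bar v$. The two characters in $t$ have ratio of order $o(\sigma)$.

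Take $\tilde X$ of principal level $N'$. The Siegel stratum of $\partial\tilde X$ contains a torus bundle over $Y_U$ with a section. This exhibits $H^1_!(Y_U,k)$ as a subquotient of $H^1(\partial\tilde X,k)$, equivariantly for $\tilde{\mathbf T}^S$ and $P(\F_\ell)$; see \cite[\S5.2]{Sch}. Let $e$ be the sum of the block idempotents of $\GL_4(\F_\ell)$ of reduced type $t\oplus t^\perp$. Then $e$ is nonzero on $H^1(\partial\tilde X,k)_{\tilde\m}$. So it is nonzero at $\tilde\m$ either on $H^2_c(\tilde X,k)$, or on $H^1(\tilde X,k)$, which is dual to $H^7_c(\tilde X,k)$.

Thus the pair $(\tilde\m,e)$, or its dual, occurs in completed cohomology with compact supports. We apply \cite[Theorem 4.3.1]{Sch}, which concerns the full Hecke algebra away from $p$. After passing to the contragredient if necessary, it gives a cohomological cuspidal $\pi$ of level $\ell$ at $\ell$, with eigenvalues lifting $\tilde\m$, on which $e$ is nonzero. By Lemma \ref{cusp}(a),
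\[
[\rho_\m]+[\rho_\m^\perp]=t+t^\perp
\]
in the Grothendieck group of $I_v$.

Now twist by a character $\chi:\pi_0(Y_U)\to k^\times$ that is unramified at $\bar v$ and has order greater than $4$ on $I_v$. We obtain $\chi[\rho_\m]+[\rho_\m^\perp]=\chi t+t^\perp$. So $[\rho_\m]-t$ is invariant under multiplication by $\chi$. It involves at most four characters, and is therefore zero.
\end{proof}

\section{Ramification at $p$}\label{s:p}

\noindent Let $\cV$ be a $\tilde G(\Z_p)$-stable $\cO$-lattice in the algebraic representation of highest weight $(11,4,1,0)$. This weight is regular. Adding $(3,2,1,0)$ gives $(14,6,2,0)$, whose six differences are distinct.

\begin{lem}\label{lift}
Let $\m$ satisfy $(*)$. Let $\tilde K\subset\tilde G(\widehat\Z)$ be a neat level with $\tilde K_p$ pro-$p$, such that $\tilde K\cap P$ is the semidirect product of $U$ and a unipotent group. Let $\Delta\subset M(\widehat\Z)$ be a finite diagonal group that is supported in $S$ and normalizes $\tilde K$.

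Then $H^4(\tilde X,\cV)_{\tilde\m}$ is torsion-free and rationally cuspidal. As a $\tilde{\mathbf T}^S[\Delta]$-module it has $H^1(Y_U,\F)_\m\otimes\chi_0$ as a subquotient, where $\chi_0$ is the reduction of a weight of $\wedge^2\mathfrak u^*\otimes\cV$, evaluated on the $p$-component of $\Delta$.
\end{lem}

\begin{proof}
By $(*)$ and Chebotarev, $\tilde\m$ is decomposed generic. So $H^i(\tilde X,\F)_{\tilde\m}=0$ for $i<4$ and $H^i_c(\tilde X,\F)_{\tilde\m}=0$ for $i>4$. This is the theorem of \cite{CS}, in the form \cite[Theorem 1.3]{Ko} that allows any CM field and any $p$. Since $\cV/\varpi$ is a successive extension of trivial modules, $H^4(\tilde X,\cV)_{\tilde\m}$ is torsion-free and maps onto $H^4(\partial\tilde X,\cV)_{\tilde\m}$.

Only the Siegel stratum contributes at $\tilde\m$, because the other strata would force a character into $\tilde\rho_\m$ (\cite[Theorem 2.4.2]{ACC}). That stratum is a disjoint union of $4$-torus bundles over Bianchi manifolds, one of which is $Y_U$. The Leray spectral sequence of this bundle has terms $H^a(Y_U,\cW_b)$, with $\cW_b[1/p]=H^b(\mathfrak u,\cV)[1/p]$. At $\tilde\m$ only $a=1,2$ occur. Hence $H^2(Y_U,\cW_2)_\m$ embeds in $H^4(\partial\tilde X,\cV)_{\tilde\m}$.

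By Kostant's theorem, each $\cW_b[1/p]$ is a sum of representations $\operatorname{Sym}^i\otimes\overline{\operatorname{Sym}}{}^j$ with $i\neq j$. These carry no cuspidal cohomology \cite{BW}, so $H^*(\partial\tilde X,\cV)_{\tilde\m}$ is torsion. Thus $H^4(\tilde X,\cV)_{\tilde\m}[1/p]$ is interior. As the weight is regular, it is cuspidal \cite{Wa}.

Let $\cW$ be the torsion-free quotient of $\cW_2$. The group $H^1(Y_U,\cW)_\m$ is both torsion and torsion-free, so $H^1(Y_U,\cW/\varpi)_\m=H^2(Y_U,\cW)_\m[\varpi]$. Also $H^2(Y_U,\cW)$ is a quotient of $H^2(Y_U,\cW_2)$. Finally $\cW/\varpi$ contains a $U_p$-fixed line on which $\Delta$ acts by some $\chi_0$, and $H^1(Y_U,\cdot)_\m$ is left exact.
\end{proof}

For $v\mid p$, let $\cX_d$ be the Emerton--Gee stack of rank $d$ for $F_v$. Its reduced substack is algebraic of dimension $[F_v:\Q_p]\,d(d-1)/2$, and framed deformation rings are versal to $\cX_d$ with relative dimension $d^2$ \cite[Theorem 1.2.1, Proposition 3.6.3]{EG}. Let $R_v$ be the quotient of the framed deformation ring of $\rho_\m|_{\Gal_{F_v}}$ cut out by $\cX_{2,\red}$. Then
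\begin{equation}\label{dimRv}
\dim R_v\le4+[F_v:\Q_p].
\end{equation}

Now let $U=U(N')$, where $N'$ is divisible exactly by the primes in $S$. Let $Q$ be a finite set of primes $q\equiv1\pmod p$ that lie outside $S$ and split in $F$. Let $U_Q\subset U$ consist of the matrices that, modulo each $v\mid q\in Q$, are upper triangular with diagonal entries of order prime to $p$. Let $\Delta_Q$ be the Sylow $p$-subgroup of the diagonal torus of $\prod_{q\in Q}\GL_2(\cO_F/q)$. It has four cyclic factors for each $q$. Let $T_Q$ be the image of $\mathbf T^{S\cup Q}[\Delta_Q]$ in the endomorphisms of $H^1(Y_{U_Q},A)_\m$.

\begin{prop}\label{deform}
Assume $(*)$. There are a nilpotent ideal $\mathfrak I\ni p$ of $T_Q$, of exponent bounded independently of $Q$, and a deformation $\rho$ of $\rho_\m$ to $T_Q/\mathfrak I$, unramified outside $S\cup Q$, such that:
\begin{enumerate}
\item[(a)] For $v\mid q\in Q$ and $\tau\in I_v$, the characteristic polynomial of $\tilde\rho(\tau)$ is $\prod_{i=1}^4(X-\delta_{q,i}(\tau))$, where the $\delta_{q,i}$ are tame characters mapping onto the four cyclic factors at $q$.
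\item[(b)] For $v\mid p$, the restriction $\rho|_{\Gal_{F_v}}$ is classified by $R_v$.
\end{enumerate}
\end{prop}

\begin{proof}
The module $H^1(Y_{U_Q},A)_\m$ has a filtration of length $r$ whose graded pieces embed in $H^1(Y_{U_Q},k)_\m$. So we may take $r=1$ and work over $\F$. Scholze's theorem gives $\rho$ over a quotient $\bar T$ of $T_Q$ of the required kind.

Apply Lemma \ref{lift} with $S\cup Q$ in place of $S$. Take $\tilde K$ principal of level $N'$ away from $Q$, and defined like $U_Q$ at $Q$. The image $\tilde T$ of $\tilde{\mathbf T}^{S\cup Q}[\Delta_Q]$ on $H^4(\tilde X,\cV)_{\tilde\m}$ is local, reduced and $\cO$-flat, and it maps to $\bar T$. The $r_\pi$ together form a representation over $\tilde T[1/p]$. By Chebotarev, its characteristic polynomials lie in $\tilde T[X]$ and map to those of $\tilde\rho$. An eigenvector for $\Delta_Q$ in $\pi_q^{\tilde K_q}$ places $\pi_q$ in the corresponding principal series. So (a) follows from Lemma \ref{cusp}(a).

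For (b), let $\mathcal E$ be the image of $\tilde T[\Gal_F]$ in $M_4(\tilde T[1/p])$. By $(*)$, the representations $\rho_\m$ and $\rho_\m^\perp$ are irreducible and not isomorphic, so $\bar T[\Gal_F]$ maps onto $M_2(\bar T)^2$. Comparing traces shows that $(\rho,\rho^\perp)$ factors through $\mathcal E$. By \cite[Theorem 2.22]{Che}, in a suitable basis
\[
\mathcal E=\begin{pmatrix}M_2(\tilde T)&M_2(\mathfrak b)\\ M_2(\mathfrak c)&M_2(\tilde T)\end{pmatrix},\qquad \mathfrak b,\mathfrak c\subset\tilde T[1/p].
\]
It follows that $\mathfrak{bc}$ maps to zero in $\bar T$, and that the diagonal blocks map to $\rho$ and $\rho^\perp$.

Conjugating by $\operatorname{diag}(z,z,1,1)$ gives a representation over $T'=\tilde T[\mathfrak bz,\mathfrak cz^{-1}]\subset\tilde T[1/p][z^{\pm1}]$. It specializes to $\tilde\rho$ under the map $T'\to\bar T$ that kills $\mathfrak bz$ and $\mathfrak cz^{-1}$. The corresponding completion of $T'$ is reduced and $\cO$-flat. Each of its $\overline\Q_p$-points gives one of the $r_\pi$: since $r_\pi$ is semisimple, $\mathfrak b$ and $\mathfrak c$ vanish at $\pi$ together or not at all. By Lemma \ref{cusp}(b) and \cite[Proposition 4.8.10, Theorem 4.8.12]{EG}, $\tilde\rho|_{\Gal_{F_v}}$ is therefore a $\bar T$-point of the special fibre $\mathcal Z$ of a finite union of potentially semistable stacks. This $\mathcal Z$ is a closed algebraic substack of $\cX_4$ of finite type, independent of $Q$.

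Let $\mathcal Y$ be its preimage under the direct sum map $\cX_2\times\cX_2\to\cX_4$. Fix $\zeta\neq1$ in $\F^\times$, of order $m$. A splitting into two summands of rank two is the same as an automorphism $\vartheta$ with $\vartheta^m=1$ and eigenvalues $1,1,\zeta,\zeta$. So $\mathcal Y$ is open and closed in the $m$-torsion of the inertia stack of $\mathcal Z$, and is algebraic of finite type. Its nilradical has finite exponent, and $\mathcal Y_\red\subset\cX_{2,\red}\times\cX_{2,\red}$. Enlarging $\mathfrak I$ accordingly gives (b).
\end{proof}

The next result will exclude certain dihedral representations in Section \ref{s:count}.

\begin{prop}\label{weights}
Let $L_0=\operatorname{Sym}^i\otimes\overline{\operatorname{Sym}}{}^j$ over $k$, and let $p\nmid N'$ be large in terms of $i$ and $j$. Suppose that $\m$ satisfies $(*)$ and occurs in $H^1(Y_{U(N')},L_0)$. Then for $v\mid p$, the ratio of the two characters in $(\rho_\m|_{I_v})^{\rm ss}$ does not have order $2$.
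\end{prop}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of $i$ and $j$. The module $L_0$ embeds in the representation induced from one of its weights. So $\m$ occurs in $H^1$ at pro-$p$ Iwahori level, in an eigenspace for a bounded algebraic character of the diagonal torus over $\F_p$. Apply Lemma \ref{lift} with $\Delta$ equal to this torus. We obtain $\pi$ lifting $\tilde\m$ such that $\pi_p$ lies in a tame principal series attached to the Teichm\"uller lift of a bounded character.

Pass to an unramified extension $K$ of $\Q_p$, of degree $d$, over which $\rho_\m$ is reducible. Put $e=p^d-1$, and let $\omega_m$ ($m\in\Z/d$) be the fundamental characters. By Lemma \ref{cusp}(c), $r_\pi$ becomes semistable over $K((-p)^{1/e})$. Its type is a sum of lifts of characters $\prod\omega_m^{a_m}$ with $|a_m|\le C$, where $C$ is bounded. After a fixed twist, its Hodge--Tate weights lie in $[0,14]$.

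A character occurring in the reduction of $r_\pi$ corresponds to a rank one subquotient $\bigoplus_m\F[[u]]\,e_m$ of the reduction of the Kisin module with descent data \cite{Ki1}. Here $\phi(e_m)$ is a unit times $u^{r_m}e_{m+1}$, with $0\le r_m\le14e$. We may choose $e_m$ so that inertia acts on it through a character of the type. Then $u^{-k_m}e_m$ is invariant for some integer $k_m$ with $|k_m|\le Ce/(p-1)$.

These invariant vectors form a basis of the descended \'etale $\phi$-module. In this basis $\phi$ is given by units times $(u^e)^{b_m}$, where $b_m=(r_m-pk_m+k_{m+1})/e$ is bounded. So on inertia the character is a product of the $\omega_m$ with bounded exponents. A ratio of two such characters cannot equal $\omega_0^{e/2}$ when $p$ is large.
\end{proof}

\section{Vanishing of norms at Taylor--Wiles level}\label{s:TW}

\noindent Let $\m$ be $B$-large, and keep the notation of Proposition \ref{deform}. If $p$ is odd, put $E_h=\Q(\zeta_{p^h})$ and $\kappa=0$. If $p=2$, put $E_h=\Q(\zeta_{2^h},2^{1/2^h})$ and $\kappa=1$.

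Call a class in $\Psi=H^1(\Gal_{F,S},\ad\rho_\m(1))$ \emph{essential} if it restricts nontrivially to $\Gal_{FE_h}$. The other classes come from $H^1(\Gal(FE_h/F),k(1))$, which has dimension at most $2\kappa$. For odd $p$ this holds because $\zeta_p\notin F$. For $p=2$ it holds because $F\cap E_h=\Q$ and $E_h$ is unramified outside $2$.

A \emph{Taylor--Wiles prime of level $h$} is a prime $q\notin S$ that splits completely in $FE_h$ and has $\alpha_v\ne1$ for both $v\mid q$. It \emph{detects} $\psi\in\Psi$ if $\psi$ restricts nontrivially at some $v\mid q$. A \emph{Taylor--Wiles set of level $h$} consists of at most $\dim\Psi$ such primes, which together detect every essential class. Any collection of such primes that detects every essential class contains a Taylor--Wiles set.

\begin{prop}\label{TW}
There is an integer $a=a(U,\m,r)$ with the following property. Let $Q$ be a Taylor--Wiles set of level $h\ge a+2$, and put $\Delta=\Delta_Q$. Then the trace from $\Delta^{2p^a}$-invariants to $\Delta^2$-invariants in $H^1(Y_{U_Q},A)_\m$ is zero.
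\end{prop}

\begin{proof}
Let $\mathcal M$ be the module of $\Delta^{p^h}$-invariants, and let $T$ be the quotient of $T_Q$ that acts faithfully on it. Let $\bar T=T/\mathfrak IT$. In this proof, ``bounded'' means bounded independently of $Q$ and $h$.

\emph{Step 1: a ring of small dimension.} For $v\in S$ prime to $p$, let $R_v$ be the full framed deformation ring modulo $p$. It has dimension $4$ by \cite{DHKM}. By \eqref{dimRv}, the ring $R_0=\widehat\bigotimes_{v\in S}R_v$ has dimension at most $4|S|+2$. For odd $p$, put $R=R_0$.

Suppose $p=2$. Then $2$ is a $2^h$-th power modulo each $q\in Q$. By Proposition \ref{deform}(a), $\tilde\rho(\tau)$ is unipotent for $\tau\in I_v$ lifting $\operatorname{Art}_v(2)$, where $v\mid q$. After dividing $\bar T$ by an ideal of bounded exponent, we have $\det\rho(\operatorname{Art}_v(2))=1$ at these places. Global reciprocity then says that the element
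\[
\beta=\prod_{v\in S}\det\rho(\operatorname{Art}_v(2))-1
\]
of $R_0$ vanishes in $\bar T$. Put $R=R_0/\beta$. Twisting at one place $v\mid2$ by the universal unramified character preserves $\cX_{2,\red}$. It defines a local map $R_0\to R[[x]]$ that lifts the projection and sends $\beta$ to $(1+x)^{2v(2)}-1$. This map is finite, so $\dim R\le\dim R_0-1$.

In both cases $\dim R\le4|S|+2-\kappa$. The global deformation ring framed at $S$ is generated over the local framed rings by $g$ elements. By \cite[Lemma 3.2.2]{Ki2} and the Greenberg--Wiles formula we may take
\[
g=2\kappa-\kappa+4|Q|-4 .
\]
The four terms bound the dual Selmer group and account for $H^0(F,\ad\rho_\m(1))$, the $2|Q|$ places above $Q$, and the complex place. Put $D=4|Q|+4|S|-1$. We obtain a local homomorphism
\[
R_\infty=R[[X_1,\dots,X_g]]\longrightarrow\bar T[[y_1,\dots,y_{4|S|-1}]],\qquad \dim R_\infty\le D-1 .
\]
Its image contains the framing variables $y_i$ and the coefficients of all characteristic polynomials of $\tilde\rho$. Since $|Q|$ is bounded, only finitely many rings $R_\infty$ occur.

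\emph{Step 2: a uniform relation.} For each $q\in Q$, choose a generator $\tau$ of tame inertia and put $x_{q,i}=\delta_{q,i}(\tau^2)-1$. Let $s_{q,1},\dots,s_{q,4}$ be the elementary symmetric functions of the $x_{q,i}$. By Proposition \ref{deform}(a), the $D$ elements $s_{q,j}$ and $y_i$ lift to the maximal ideal of $R_\infty$.

Since $k$ is infinite and $\dim R_\infty\le D-1$, the ideal generated by these lifts has a reduction generated by $D-1$ independent linear combinations of them. Complete these to a basis $t_0,t_1,\dots,t_{D-1}$ of the linear forms in $s$ and $y$, with coefficients lifted to $A$. Apply the uniform Brian\c con--Skoda theorem \cite[Theorem 4.13]{Hu} to $R_{\infty,\red}$. Since all nilpotent ideals involved have bounded exponent, we obtain a bounded $b$ with
\begin{equation}\label{BS}
t_0^b\in(t_1,\dots,t_{D-1})\,T[[y]].
\end{equation}

\emph{Step 3: conclusion.} In the power series ring $A[[x,y]]$, the elements $t_1,\dots,t_{D-1},t_0$ form a regular sequence. The ideal $(t)$ they generate contains every $x_{q,i}^4$. Choose a bounded $a$ such that $(1+x_{q,i})^{p^a}-1\in(t)^{b+1}$ for all $q$ and $i$. For $h\ge a+2$, these elements generate the kernel of the map $A[[x]]\to A[\bar\Delta]$, where $\bar\Delta=\Delta^2/\Delta^{2p^a}$.

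Let $w$ be fixed by $\Delta^{2p^a}$, so that $w\in\mathcal M$. For $\phi\in\Hom_A(\mathcal M,A)$ put $f_\phi=\sum_{\delta\in\bar\Delta}\phi(\delta^{-1}w)\,\delta$. The map $\phi\mapsto f_\phi$ is $\Delta^2$-linear for the transpose action of $T$. Lift $f_\phi$ to $A[[x]]$. Then \eqref{BS} gives
\[
t_0^bf_\phi\in(t_0^{b+1},t_1,\dots,t_{D-1})\subset A[[x,y]].
\]
By regularity, $f_\phi\in(t)$. So its constant term $\phi(\sum_{\delta\in\bar\Delta}\delta w)$ vanishes. This holds for every $\phi$, and the proposition follows.
\end{proof}

\section{A local norm relation}\label{s:norm}

\noindent Let $V$ be the rational quadratic space of $f$, and let $G=\Spin(V)$. A \emph{Bianchi subgroup} is a group $H=\Spin(W)\cong\operatorname{Res}_{F/\Q}\SL_2$, where $W\subset V$ is an isotropic subspace of signature $(3,1)$ whose field $F$ has discriminant less than $-8$. Call a prime $q$ \emph{good} if it is odd, the lattice $\Z_q^{n+1}$ is self-dual and splits along $W\oplus W^\perp$, and $K_q=G(\Z_q)$ meets $H$ in $\SL_2(\cO_F\otimes\Z_q)$. Almost all primes are good.

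Let $q\equiv1\pmod{p^{r+1}}$ be good and split in $F$, so that $H(\Q_q)=\SL_2(\Q_q)^2$. Put $d(t)=\operatorname{diag}(t,t^{-1})$ and
\[
\lambda_1(t)=(d(t),d(t)),\qquad\lambda_2(t)=(d(t),d(t)^{-1}).
\]
Both act on $V$ with weights $2,0,\dots,0,-2$, and they are conjugate in $G(\Q_q)$. Since $q=1$ in $A$, the Satake isomorphism identifies the spherical Hecke algebra with the Weyl invariants in $A[X_*]$. Here $X_*$ is the cocharacter lattice of a maximal split torus. Define
\[
P_q(X)=\prod_{\lambda}(X-[\lambda]),
\]
where $\lambda$ runs over the Weyl orbit of $\lambda_1$. This orbit is stable under inversion. The polynomial $P_q$ is monic of degree at most $n+1$, has coefficients in the Hecke algebra, and does not depend on $H$.

Let $\mu\subset\Z_q^\times$ be the group of roots of unity of $p$-power order, and let $Z=\mu\cap\{\pm1\}$. The element $\lambda_1(-1)=\lambda_2(-1)$ is central in $G$. So $\Delta_i=\lambda_i(\mu)/\lambda_i(Z)$ acts on $\Pi=A[G(\Q_q)/K_q]$. Write $\Nm_i$ for the sum of its elements. Let $\cN_H$ be the upper unipotent subgroup of $H(\Q_q)$, let $J=A[\cN_H\backslash G(\Q_q)/K_q]$ be the Jacquet module of $\Pi$, and let $\phi_0$ be the identity coset.

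\begin{prop}\label{norm}
In $J$ we have $P_q(\lambda_1(q))\,P_q(\lambda_2(q))\,\phi_0\in\Nm_1\Nm_2J$.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{tate}
P_q(\lambda_i(q))\,\Pi^{\Delta_i}\subset\Nm_i\Pi\qquad(i=1,2).
\end{equation}
Let $C\cN$ be the parabolic subgroup of $G(\Q_q)$ defined by $\lambda_i$, where $C$ is the centralizer of $\lambda_i$. The group $\cN$ is a vector space on which $\lambda_i(t)$ acts by $t^2$. By the Iwasawa decomposition, $G(\Q_q)/K_q$ is the disjoint union over $l\in C/K_C$ of the sets $\cN/(\cN\cap lK_ql^{-1})$, where $K_C=C\cap K_q$. For $t\in\mu\setminus Z$, the number $t^2-1$ is a unit. So $\Delta_i$ fixes $C/K_C$ and acts freely on its complement.

Since $|\Delta_i|=0$ in $A$, free orbits contribute nothing to invariant sums. Hence restriction $\Pi^{\Delta_i}\to A[C/K_C]$ intertwines a Hecke operator with its restriction to $C$. For the same reason, that restriction equals its constant term along $\cN$. The central element $\lambda_i(q)$ acts on $A[C/K_C]$ as the Hecke operator $[\lambda_i]^{\pm1}$, which is a root of $P_q$. So for invariant $\phi$, the function $P_q(\lambda_i(q))\phi$ vanishes on the fixed set and is a norm. This proves \eqref{tate}.

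Take $i=1$. Then $\cN_H\subset\cN$, and $\lambda_1(s)\lambda_2(t)$ acts on $\cN/\cN_H\cong W^\perp$ by $s^2$. A point of $\cN_H\backslash G(\Q_q)/K_q$ is a pair $(l,z)$ with $z\in\cN/\cN_H(\cN\cap lK_ql^{-1})$. If $z\ne0$, its stabilizer in $\Delta_1\times\Delta_2$ lies in $\Delta_2$.

The image of $P_q(\lambda_1(q))\phi_0$ in $J$ is invariant under $\Delta_1\times\Delta_2$. By \eqref{tate} it vanishes at the points with $z=0$. It therefore equals $\Nm_1w$ for some $w\in J^{\Delta_2}$. Lift $w$ to $\Pi$, and average over a large compact open subgroup of $\cN_H$ that is stable under the diagonal torus over $\Z_q$. This gives a $\Delta_2$-invariant lift, to which we apply \eqref{tate} with $i=2$.
\end{proof}

\section{Proof of the restriction theorem}\label{s:restr}

\begin{thm}\label{restr}
There is a constant $B=B(n)$ with the following property. Let $\nu=10(n+1)$, and let $H_1,\dots,H_\nu$ be Bianchi subgroups with distinct fields $F_i$. Let $\Gamma''=G(\Q)\cap\prod K_\ell$ be a congruence subgroup. Let $S$ contain the divisors of $30p\prod\operatorname{disc}F_i$, and assume that every $\ell\notin S$ is good for all $H_i$ and has $K_\ell=G(\Z_\ell)$. Let $\M$ be a maximal ideal of the Hecke algebra of $G$ away from $S$.

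Then there is an index $i$ such that restriction followed by projection,
\[
H^1(\Gamma'',A)_\M\longrightarrow H^1(\Gamma''\cap H_i,A)_\n,
\]
is zero for every $B$-large $\n$.
\end{thm}

\begin{proof}
Write $E=H^1(\Gamma'',A)_\M$. By \eqref{inv}, we may replace each $\Gamma''\cap H_i$ by a smaller group $\Lambda_U$, with $U=U(N')$ as in Proposition \ref{deform}. Only finitely many $B$-large ideals $\m$ occur at these levels. Fix $h\ge r+1$ such that Proposition \ref{TW} applies to all of them.

Call a Taylor--Wiles prime $q=v\bar v$ for $\m$ \emph{resonant} if $P_q\bmod\M$ has a root in the set $\{\alpha_v^{\pm1}\alpha_{\bar v}^{\pm1}\}$. The theorem follows from the two steps below.

\emph{Step 1. Suppose that $\m$ has a Taylor--Wiles set $Q$ of level $h$ with no resonant prime. Let $\n$ lie under $\m$, and let $x\in H^1(\Lambda_U,A)_\n$ be the image of an element of $E$. Then $(x_!)_\m=0$.}

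Let $\cH$ be the direct limit of the groups $H^1(\Lambda,A)_\n$ as the level shrinks at $Q$. Here we localize using operators away from $S\cup Q$; by Chebotarev this changes nothing at level $U$. By \eqref{inv}, $\cH$ is an admissible representation of $\prod_{q\in Q}H(\Q_q)$, and its invariants are the cohomology groups at finite level.

Translating a class in $E$ by $\prod G(\Q_q)$ and then restricting defines a map $\bigotimes_q\Pi\to\Hom(E,\cH)$. It is equivariant for $\prod H(\Q_q)$ and for the Hecke operators of $G$ at $Q$. Let $\Phi$ be the induced map on Jacquet modules.

On the image of spherical vectors in the Jacquet module, the element $d(q)+d(q)^{-1}$ at $v$ acts as a Hecke operator, with residual eigenvalue $\alpha_v+\alpha_v^{-1}$. Consider the module generated by $\Phi(\otimes\phi_0)$ under the $\lambda_i(q)^{\pm1}$ and the Hecke operators of $G$ at $Q$. It has finite length. Since no $q$ is resonant, every $P_q(\lambda_i(q))$ is invertible on it. By Proposition \ref{norm}, $\Phi(\otimes\phi_0)$ lies in the image of $\prod_q\Nm_1\Nm_2\circ\,\Phi$.

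The invariants of a pro-$q$ Iwahori subgroup map isomorphically onto the invariants of the pro-$q$ diagonal torus in the Jacquet module \cite{Vi}. We average over the prime-to-$p$ part of the compact torus and conclude that
\[
x=\prod_{q\in Q}\Nm_1\Nm_2\,w,\qquad w\in H^1(\Lambda_{U_Q},A),
\]
where $w$ is fixed by $Z_Q=\prod_q\lambda_1(Z)$.

Let $\Delta_0\subset\Delta=\Delta_Q$ consist of the matrices $\operatorname{diag}(*,1)$. It acts simply transitively on the components of $Y_{U_Q}$ that lie over the identity component of $Y_U$. So the pullback of $x_!$ is the trace of $w_!$ from $Z_Q$-invariants to $\Delta'$-invariants, where $\Delta'=\Delta_0\prod_q\lambda_1(\mu)\lambda_2(\mu)$. We have
\[
Z_Q\subset\Delta^{2p^a}\subset\Delta^2\subset\Delta' .
\]
By Proposition \ref{TW}, this trace vanishes at $\m$. Pullback is injective at $\m$, so $(x_!)_\m=0$.

\emph{Step 2. For some $i$, every $B$-large $\m$ over $F_i$ has such a set $Q$.}

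Suppose not. Then for each $i$ there are a $B$-large $\rho_i$ and an essential class $\psi_i$ such that every Taylor--Wiles prime of level $h$ detecting $\psi_i$ is resonant.

Choose $\sigma\in\Gal_{E_h}$ at random for Haar measure, and put $\eta=2/(B^{1/3}-1)$. In a coset of $\PSL_2(\F')$ in $\PGL_2(\F')$, the elements with given eigenvalue ratios form a proportion at most $2/(|\F'|-1)\le\eta$. Let $\mathcal A_i$ be the event that $\sigma\in\Gal_{F_i}$, that $\rho_i(\sigma)$ and $\rho_i^c(\sigma)$ both have distinct eigenvalues, and that $\psi_i(\sigma)\notin(\sigma-1)\ad\rho_i$.

By Lemma \ref{group}(b), $\psi_i$ restricts to a nonzero homomorphism on $\Gal_{F_iE_h}\cap\ker\mathbb P\rho_i$. By the same lemma, it remains nonzero modulo $(\sigma-1)\ad\rho_i$ when $\rho_i(\sigma)$ has distinct eigenvalues. So the last condition holds on at least half of each such coset of this subgroup. For large $B$, the event $\mathcal A_i$ therefore has probability at least $\frac12(\frac12-2\eta)\ge\frac15$. The expected number of events that occur is at least $2(n+1)$. Hence more than $n+1$ of them occur with probability at least $1/10$.

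For $\sigma\in\Gal_{F_i}$, let $\Sigma_i$ be the set of products of an eigenvalue ratio of $\rho_i(\sigma)$ with one of $\rho_i^c(\sigma)$. By Lemma \ref{group}(a), for $i\neq j$ the sets $\Sigma_i$ and $\Sigma_j$ are both defined and meet with probability at most $8\eta$. Choose $B$ so that $4\nu^2\eta<1/10$. Then there is a $\sigma$ for which more than $n+1$ events $\mathcal A_i$ occur and the corresponding sets $\Sigma_i$ are disjoint.

By Chebotarev, $\sigma$ agrees with a Frobenius element at some $q\notin S$ on a finite extension through which all these data factor. For each of these indices, $q$ is a Taylor--Wiles prime detecting $\psi_i$. So $P_q\bmod\M$ has a root in each of these sets $\Sigma_i$. This is impossible, since its degree is at most $n+1$.
\end{proof}

\part{Growth of torsion in homology}

\section{Eigensystems that are not large}\label{s:count}

\noindent From now on $B=B(n)$, and $N$ runs through a balanced sequence. Fix a neat congruence subgroup $\Gamma'=G(\Q)\cap\prod K_\ell$ that maps into $\Gamma$. We identify it with its image, which has finite index. For a Bianchi subgroup $H$, put $\Lambda=\Gamma'\cap H$ and $\Lambda_N=\Lambda\cap\Gamma(N)$.

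Fix a multiple $N_0$ of $30\operatorname{disc}F$ such that $\Lambda(N_0N)\subset\Lambda_N$ for all $N$. We take $N_0$ divisible by all primes up to a large bound that depends on $\Gamma'$, on $L$, and on the finitely many Bianchi subgroups to be used. For a prime $p$, we take Hecke operators away from $pN_0N$, and we write $\mathbb L_p=L^*\otimes\Q_p/\Z_p$.

\begin{prop}\label{count}
For large $N$ there is a central idempotent $e\in\Q[\Lambda/\Lambda_N]$ with
\[
\dim e\,\Q[\Lambda/\Lambda_N]\le2^{-\omega(N)/4}\,[\Lambda:\Lambda_N]
\]
and with the following property. For every prime $p$ there is a central idempotent $e_p\in\Z_{(p)}[\Lambda/\Lambda_N]$ with $e_pe=e_p$, which acts as the identity on $H^1(\Lambda_N,\mathbb L_p\otimes W(k))_\n$ for every $\n$ that is not $B$-large.
\end{prop}

\begin{proof}
Put $\epsilon=1/100$ and $\omega=\omega(N)$, and fix constants $B\ll B'\ll B''$. Let $\cC$ be the set of primes $\ell\,\|\,N$ that split in $F$, exceed $N_0$ and $B''$, and are such that each of $\ell\pm1$ has two prime factors in $(B',B'']$. For large $B''$, the last condition holds for a proportion of the split primes arbitrarily close to $1$. As the sequence is balanced, for large $N$ we have $|\cC|\ge(\frac12-\epsilon)\omega$. Also, at most $(\frac12+3\epsilon)\omega$ places of $F$ divide $N_0N$ without lying over $\cC$.

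By strong approximation, $\Lambda/\Lambda_N$ has the direct factor $\prod_{\ell\in\cC}\SL_2(\F_\ell)^2/\{\pm1\}$. Let $\chi=\bigotimes\chi_\ell$ be an irreducible complex character of this factor. Call $\ell$ \emph{regular} for $\chi$ if, at both $v\mid\ell$, the toral order of $\chi_\ell$ has two distinct prime factors greater than $B$. In that case the toral order divides $\ell-\epsilon_v$ for a unique sign $\epsilon_v$, and its prime-to-$p$ part exceeds $B$ for every $p$.

Call $\chi$ \emph{exceptional} if, after omitting one prime from $\cC$, one of the following holds.
\begin{enumerate}
\item[(i)] We have $\epsilon_v=\epsilon_{\bar v}$ above every regular $\ell$.
\item[(ii)] Some quadratic character $\eta$ of $\Gal_F$, unramified outside $N_0N$, is unramified with $\eta(\mathrm{Frob}_v)=\epsilon_v$ at every $v$ above a regular $\ell$.
\end{enumerate}
The set of exceptional characters is Galois-stable. Let $e$ be the corresponding idempotent.

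\emph{The size of $e$.} Under Plancherel measure the $\chi_\ell$ are independent. Up to an error $O(1/\ell)$, each of the four pairs of tori has mass $1/4$, and the characters of the tori are uniformly distributed subject to one parity condition. So for large $B'$, the prime $\ell$ is irregular with probability at most $\epsilon$. It is regular with prescribed signs with probability at most $\frac14+\epsilon$.

The number of characters $\eta$ with a given set of ramified places is bounded. In (ii), a prime $\ell$ at which $\eta$ ramifies must be irregular. Summing over the possible ramification sets, the exceptional characters have measure
\[
O\Big(\omega\,(\tfrac12+3\epsilon)^{|\cC|}+\omega\,2^{(1/2+3\epsilon)\omega}\,(\tfrac14+5\epsilon)^{|\cC|}\Big).
\]
This is at most $2^{-\omega/4}$ for large $N$.

\emph{The idempotents $e_p$.} Consider the $p$-blocks of the product over $\cC\setminus\{p\}$ that meet the $\n$-part of $H^1(\Lambda_N,\mathbb L_p\otimes W(k))$ for some $\n$ that is not $B$-large. Let $e_p$ be the sum of the idempotents of these blocks and of their Galois conjugates. We must show the following: if $\chi$ is not exceptional and the block of $\bigotimes_{\ell\ne p}\chi_\ell$ meets the $\n$-part, then $\n$ is $B$-large.

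Let $\sigma$ be a constituent of $H^1(\Lambda_N,L^*\otimes k)_\n$ in this block. Since (i) fails, there is a regular $\ell_1\ne p$, with places $v_1$ and $\bar v_1$, such that $\epsilon_{v_1}=1$ and $\epsilon_{\bar v_1}=-1$. In particular $\sigma$ is nontrivial, so it does not occur in $H^0$. By Hochschild--Serre, $\sigma$ occurs in $H^1(Y_{U(N_0Np^b)},k)_\m$ for some $b$ and some $\m$ above $\n$. If $p\nmid N_0N$, we can choose $\m$ to occur already in $H^1(Y_{U(N_0N)},L_0)$ for a constituent $L_0$ of $L^*\otimes k$.

The boundary cohomology is induced from unipotent subgroups acting trivially. So all its constituents have $o(\cdot)$ dividing $\ell-1$, and $\sigma$ must be interior. By Proposition \ref{types}, $\rho=\rho_\m$ is tame at each $v$ above a regular $\ell\neq p$, and $\mathbb P\rho(I_v)$ is cyclic of order greater than $B$ and dividing $\ell-\epsilon_v$.

Frobenius fixes the two inertial characters at $v_1$ and interchanges those at $\bar v_1$. So $\rho$ is irreducible. A generator of tame inertia at $v_1$ has four distinct eigenvalues on $\tilde\rho$, exactly two of which are $(\ell_1-1)$-th roots of unity. Thus $(*)$ holds. The groups $\mathbb P\rho(I_{v_1})$ and $\mathbb P\rho(I_{\bar v_1})$ have different orders, so $\cK_\n$ is not normal in $\Gal_\Q$.

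It remains to exclude a solvable image. By Dickson's theorem such an image is dihedral. Let $\eta$ be the quadratic character that is trivial on its rotations. At $v$ above a regular $\ell\ne p$, inertia acts by rotations, and Frobenius centralizes or inverts them according as $\epsilon_v=1$ or $-1$. So $\eta$ is unramified at $v$ and $\eta(\mathrm{Frob}_v)=\epsilon_v$.

If $p\nmid N_0N$ and $\eta$ ramified at some $v\mid p$, then the cyclic group $\mathbb P\rho(I_v)$ would contain a reflection and so have order $2$. This contradicts Proposition \ref{weights}. Hence $\eta$ is unramified outside $N_0N$, and (ii) holds with $p$ omitted. This contradicts the choice of $\chi$.
\end{proof}

\section{Congruence subgroups of $\SO(n,1)$}\label{s:final}

\noindent Put $I_N=[\Gamma:\Gamma(N)]$. Let $\T$ be the compact torus of functions $v:\Gamma/\Gamma(N)\to L^*\otimes\R/\Z$, with the action $(\gamma v)(x)=\gamma\,v(\gamma^{-1}x)$ and the supremum metric. By Shapiro's lemma, $H^j(\Gamma,\T)$ is Pontryagin dual to $H_j(\Gamma(N),L)$. So it has $|H_j(\Gamma(N),L)_\tors|$ connected components. We count these by a covering argument, which avoids regulators.

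\begin{defn}
A family of subsets of $\T$, or of a fixed power of $\T$, is \emph{thin} if for every $\delta>0$ its members can be covered by $\exp(o(I_N))$ balls of radius $\delta$.
\end{defn}

Thinness is preserved by finite sums, finite products, closures, and the action of a fixed $\gamma\in\Gamma$. Let the idempotent $e$ of Proposition \ref{count} act on functions $\Gamma/\Gamma(N)\to L^*\otimes\R$ by left translation of the argument. This action commutes with $\Lambda$. Let $\T_e\subset\T$ be the subtorus defined by its image.

\begin{lem}\label{thin}
Let $u\ne1$ be a unipotent element of $\Gamma$.
\begin{enumerate}
\item[(a)] If $X$ is thin, so is $\{v:(u-1)v\in X\}$.
\item[(b)] There is a thin subtorus $\T_0$ with $\T=(u-1)\T+\T_0$. The same identity holds for the $m$-torsion subgroups, for every $m$.
\item[(c)] The torus $\T_e$ is thin.
\end{enumerate}
\end{lem}

\begin{proof}
The lengths of the orbits of $u$ on $\Gamma/\Gamma(N)$ tend to infinity. For (b), take the functions supported on a set of orbit representatives.

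For (a), fix $R\geq2$ and cut the orbits into segments of length between $R$ and $2R$. The powers of $u$ grow polynomially on $L^*$. So $v$ is known to within $\delta$ once $(u-1)v$ and the values of $v$ at the initial points are known to within $\delta R^{-C}$. The logarithm of the covering number is thus $O(I_NR^{-1}\log(R/\delta))+o(I_N)$. Now let $R\to\infty$.

For (c), the image of $e$ has dimension $O(2^{-\omega(N)/4}I_N)$. It has a basis of integral vectors of norm $O(I_N)$, obtained by applying $[\Lambda:\Lambda_N]\,e$ to basis vectors. The parallelepiped they span maps onto $\T_e$. So the logarithm of the covering number is $O_\delta(2^{-\omega(N)/4}I_N\log N)$. This is $o(I_N)$ because the sequence is balanced.
\end{proof}

Fix a unipotent element $u\ne1$ of $\Gamma'$, fixing an isotropic line $\xi\subset V$. Call a cocycle $z$ with values in $\T$ \emph{normalized} if $z(u)\in\T_0$. Every cocycle is cohomologous to a normalized one. We view cocycles as points of a power of $\T$, by evaluating them on generators.

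\begin{prop}\label{cocycles}
The set of normalized cocycles $\Gamma\to\T$ is thin.
\end{prop}

\begin{proof}
For a set $X$ of cocycles, let $\Theta(X)$ be the set of $\gamma$ for which $\{z(\gamma):z\in X\}$ is thin. It is a subgroup. The identity $z(gu'g^{-1})=(1-gu'g^{-1})z(g)+g\,z(u')$ and Lemma \ref{thin}(a) give, for unipotent $u'\neq1$,
\begin{equation}\label{conjthin}
u'\in\Theta(X)\text{ and }gu'g^{-1}\in\Theta(X)\quad\Longrightarrow\quad g\in\Theta(X).
\end{equation}
Taking for $u'$ a power of $u$, we see that it suffices to treat cocycles on $\Gamma'$. Torsion points are dense in a closed subgroup of a torus, so it suffices to treat cocycles of finite order.

Let $g_1,\dots,g_m$ generate $\Gamma'$. For each $j$, choose a hyperbolic plane containing $\xi$ and $g_j\xi$. Its orthogonal complement is definite of dimension $n-1\ge3$, so it contains planes with infinitely many different discriminants. This is where $n\ge4$ is used. We may therefore choose Bianchi subgroups $H_{j,1},\dots,H_{j,\nu}$ with distinct fields, whose spaces $W$ contain both $\xi$ and $g_j\xi$. Let $\Lambda_{j,i}$ and $e_{j,i}$ be the groups and idempotents of Section \ref{s:count}.

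For a function $\iota:\{1,\dots,m\}\to\{1,\dots,\nu\}$, let $X_\iota$ be the set of normalized cocycles on $\Gamma'$ such that, for every $j$, the restriction to $\Lambda_{j,\iota(j)}$ is cohomologous to a cocycle with values in $\T_{e_{j,\iota(j)}}$.

\emph{Each $X_\iota$ is thin.} Put $\Theta=\Theta(X_\iota)$, so that $u\in\Theta$. The unipotent elements of $\Gamma'$ fixing $\xi$ commute with $u$, so they lie in $\Theta$ by \eqref{conjthin}. The group $\Lambda=\Lambda_{j,\iota(j)}$ contains such an element $u_1\ne1$. On $\Lambda$ write $z=z'+\partial v$, where $z'$ takes values in the thin torus. Then $(u_1-1)v=z(u_1)-z'(u_1)$ ranges over a thin set. So does $v$, and hence $\Lambda\subset\Theta$. But $\Lambda$ also contains a unipotent $u_2\ne1$ fixing $g_j\xi$, and $g_j^{-1}u_2g_j$ fixes $\xi$. By \eqref{conjthin}, $g_j\in\Theta$. Thus $\Theta=\Gamma'$.

\emph{The $X_\iota$ account for all classes.} Put $\Gamma'_N=\Gamma'\cap\Gamma(N)$. The group $H^1(\Gamma',\T_\tors)$ is a direct sum of copies of the groups $H^1(\Gamma'_N,\mathbb L_p)_\M$, over all $p$ and $\M$. Fix $p$, $\M$ and $j$. Extension of scalars to $W(k)$ is harmless, because $B$-largeness is preserved by automorphisms of $k$.

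For each $r$, apply Theorem \ref{restr} at a level that is deep enough at $p$ to trivialize $L^*/p^r$. By \eqref{inv}, its conclusion descends to $H^1(\Gamma'_N,L^*/p^r)_\M$. Some index $i=\iota(j)$ works for infinitely many $r$, and hence for $\mathbb L_p$. The $\M$-part is stable under deck transformations, so the conclusion holds on every orbit of $\Lambda_{j,i}$ in $\Gamma/\Gamma(N)$.

By Proposition \ref{count}, $e_p$ therefore fixes the restriction to $\Lambda_{j,i}$ of every class in the $\M$-part. Such a restriction is represented by a cocycle with values in $e_p\T[p^\infty]\subset\T_{e_{j,i}}$. So each class in the $\M$-part has a representative in $X_\iota$.

Every normalized cocycle of finite order thus has the form $\sum_\iota z_\iota+\partial v$, with $z_\iota\in X_\iota$ and $(u-1)v\in\T_0$. There are $\nu^m$ functions $\iota$, and $v$ ranges over a thin set. The proposition follows.
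\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The cocycles form a closed subgroup of a power of $\T$. It is defined by integral linear equations whose coefficient vectors have $\ell^1$-norm bounded independently of $N$. A sufficiently small solution therefore lifts to a real solution. So distinct components lie at distance at least some $\delta_0>0$ that is independent of $N$. Every component contains a normalized cocycle, and the coboundaries form a connected subgroup. By Proposition \ref{cocycles}, $H^1(\Gamma,\T)$ has $\exp(o(I_N))$ components. This is the case $j=1$. The case $j=0$ follows in the same way, since $\T^\Gamma$ is thin by Lemma \ref{thin}(a).

Each class in $H^1(\Gamma,\T[p])=H^1(\Gamma(N),L^*/p)$ has a normalized representative with values in $\T[p]$. Such cocycles are uniformly separated, so there are $\exp(o(I_N))$ of them. This gives the statement on mod $p$ homology.

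Let $\overline X$ be the Borel--Serre compactification of $\Gamma(N)\backslash\mathbb H^n$. By Poincar\'e--Lefschetz duality and universal coefficients,
\[
H_{n-2}(\Gamma(N),L^*)_\tors\cong H_1(\overline X,\partial\overline X;L)_\tors .
\]
Let $P_1,\dots,P_t$ represent the cusp stabilizers in $\Gamma$. The Pontryagin dual of $H_1(\overline X,\partial\overline X;L)$ is the group of tuples $(z,v_1,\dots,v_t)$, with $z$ a cocycle and $z|_{P_i}=\partial v_i$, modulo the connected subgroup of tuples $(\partial v,v,\dots,v)$. Each $P_i$ contains a nontrivial unipotent element. So the tuples with $z$ normalized form a thin set, by Proposition \ref{cocycles} and Lemma \ref{thin}(a). The same count of components gives the case $j=n-2$.

Finally, $\Gamma(N)$ has cohomological dimension $n-1$, so its homology is torsion-free in degrees $j\ge n-1$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor4} and \ref{cor5}]
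For $n=4$ we have $\delta=0$, and Theorem \ref{main} covers every degree. By duality, $\dim H_3(\Gamma(N),\F_p)$ is at most $\dim H^1(\Gamma(N),\F_p)$ plus the number of cusps, which is $o(I_N)$. The Euler characteristic then determines the limit in degree $2$.

For $n=5$, the theorem covers every $j\neq2$, and $H^{j+1}(\Gamma(N),L)_\tors\cong H_j(\Gamma(N),L^*)_\tors$.
\end{proof}

\end{document}
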